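# Arithmetical Peaks of the Form Factor and Traces Modulo One

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two-point form factor of the modular group, as computed by Bogomolny, Leyvraz and Schmit, is a sum of peaks whose amplitudes are Fourier coefficients of the traces of periodic orbits. We determine which hyperbolic surfaces of finite area have such peaks. On every non-arithmetic surface, compact or not, all the amplitudes vanish: any non-zero multiple of the traces is uniformly distributed modulo one. The traces need not be algebraic. Consequently, a surface is arithmetic exactly when a certain exponential sum over its spectrum up to momentum $T$ attains the order $T^{3/2}$. The main tool is a sharp bound, valid for all these surfaces, on the concentration of sums of group matrices.

## Introduction

Classical motion is equally chaotic on all hyperbolic surfaces, but their quantum spectra are not alike. Numerically, the levels of arithmetic surfaces look almost independent, while those of other surfaces repel each other. The most precise description of this anomaly is the formula of Bogomolny, Leyvraz and Schmit [2] for the form factor of the modular group at momentum $k$, which is the central result of the last part of the lectures [1]:
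$$
K(t)=\frac1{2\pi^2k}\sum_{(p,q)=1}\Big|\frac qp\,\beta(p,q)\Big|^2\delta(t-t_{p,q}),\qquad t_{p,q}=\frac1k\ln\frac{kq}{\pi p}. \tag{1}
$$
Here $\beta(p,q)$ is the mean value of $\exp(2\pi i\,p\operatorname{tr}\gamma/q)$ over periodic orbits. The derivation of (1) is heuristic. The underlying statement about length multiplicities was proved by Peter [3] and extended to congruence groups by Lukianov [4] and Hashimoto [5]. Rigorous consequences for the spectrum were obtained by Luo and Sarnak [6] and by Rudnick [7]. All these works treat arithmetic groups.

For other groups it is not clear in advance that the peaks disappear. Some non-arithmetic groups also have exponentially large multiplicities, as observed in [8] and proved in [9], and in [1] their effect is discussed only in the diagonal approximation. Moreover, a peak needs no degeneracy at all. A small bias of the traces towards an arithmetic progression would produce one.

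Two lines of earlier work come close to this question. The first characterizes arithmetic groups by the sparseness of the *set* of traces. This was done for groups with cusps by Geninska and Leuzinger [10]. Recently Bogachev [11] proved the positive trace gap conjecture and announced, with Kolpakov, solutions of the related conjectures of Sarnak and Schmutz. Such statements do not control the position of a typical trace modulo one. The second line is the theory of random walks on tori and homogeneous spaces [12, 13, 14]. It gives equidistribution, but it needs a finite-dimensional torus or solenoid on which the group acts. Hence it applies only when the traces are algebraic, which happens for countably many surfaces.

The purpose of this paper is to settle the question for all surfaces of finite area. In Sect. 1 the results are stated and the amplitudes are related to the eigenvalues. Section 2 collects facts about the distribution of group matrices. In Sect. 3 it is shown that a sum of a bounded number of group matrices is spread evenly down to the unit scale. In Sect. 4 non-arithmeticity is expressed by means of a second absolute value. These two ingredients are combined in Sect. 5.

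## 1 Amplitudes of the Peaks

### 1.1 Main Statements

Let $\Gamma$ be a discrete subgroup of $G=\mathrm{SL}(2,\mathbb R)$ which contains $-1$ and has a fundamental domain of finite area. Cusps and elliptic elements are allowed. Constants in $O$, $\ll$ and $\asymp$ may depend on $\Gamma$, and $e(x)=\exp(2\pi ix)$.

A periodic orbit $P$ is a conjugacy class of matrices with trace $t_P=2\cosh(l_P/2)>2$. Let $l_P^0$ be the length of the corresponding primitive orbit. The prime geodesic theorem [17] states that $\sum_{t_P\le N}l_P^0\sim N^2$. We therefore put
$$
\beta_N(\xi)=\frac1{N^2}\sum_{t_P\le N}l_P^0\,e(\xi t_P).
$$
For the modular group $\beta_N(p/q)$ tends to the amplitude $\beta(p,q)$ in (1).

**Theorem 1.** *If $\Gamma$ is not arithmetic, then $\beta_N(\xi)\to0$ as $N\to\infty$, uniformly on compact subsets of $\xi\ne0$. If $\Gamma$ is arithmetic, then $\limsup|\beta_N(\xi)|>0$ for some $\xi>0$.*

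By Weyl's criterion, $\Gamma$ is thus non-arithmetic exactly when $\xi t_P$ is uniformly distributed modulo one for every $\xi\neq0$.

To pass to the spectrum, write the eigenvalues as $E_n=k_n^2+1/4$. For $k>0$ let
$$
d\mathcal N(k)=\Big[\sum_n\delta(k-k_n)-\frac1{2\pi}\frac{\varphi'}{\varphi}\Big(\frac12+ik\Big)\Big]dk ,
$$
where $\varphi$ is the scattering determinant. The second term is absent for compact surfaces. For a smooth function $w$ with compact support in $(0,\infty)$ and for $\xi>0$ define
$$
D_T(\xi)=\int w(k/T)\,e^{-i\theta(k)}\,d\mathcal N(k),\qquad \theta(k)=2k\ln\frac k{\pi\xi}-2k .
$$
When $\xi=p/q$ one has $d\theta/dE=t_{p,q}$. So $D_T(\xi)$ is the Fourier transform of the level density at a time which follows one peak of (1) as the energy changes.

**Theorem 2.** *The group $\Gamma$ is non-arithmetic if and only if $D_T(\xi)=o(T^{3/2})$ for all $\xi>0$ and all $w$. For any $\Gamma$, if $\beta_N(\xi)\to\beta$, then*
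$$
D_T(\xi)=e^{-i\pi/4}\,\frac\beta\xi\Big(\frac T\pi\Big)^{3/2}\int_0^\infty\sqrt u\,w(u)\,du+o(T^{3/2}). \tag{2}
$$

Sums with the same type of phase over the Riemann zeros were studied by Fujii [15]. They detect rational numbers.

The third statement is the main tool. Let $\|\cdot\|$ be the operator norm on real $2\times2$ matrices and let $\mathcal B$ be its unit ball. Angular brackets denote averages. Put
$$
B_N=\{\gamma\in\Gamma:\|\gamma\|\le N\},\qquad S_N(\psi)=\big\langle e(\operatorname{tr}\psi\gamma)\big\rangle_{\gamma\in B_N}.
$$
The set $B_N$ has $\asymp N^2$ elements.

**Theorem 3.** *For every $\Gamma$ there is an integer $j$ such that, for all $N\ge1$,*
$$
\int_{\mathcal B}|S_N(\psi)|^{2j}\,d\psi\ll N^{-4}.
$$
*Equivalently, if $\gamma_1,\dots,\gamma_{2j}$ are independent and uniform in $B_N$, then $\gamma_1+\dots+\gamma_j-\gamma_{j+1}-\dots-\gamma_{2j}$ falls in any given unit ball with probability $O(N^{-4})$.*

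This order is the best possible, because the sum is confined to a region of volume $O(N^4)$. The absence of any logarithmic loss is essential in Sect. 5. The case $j=2$ of the counting problem for the modular group was raised by Bourgain and Kontorovich [16].

### 1.2 Sums over Eigenvalues

We first deduce Theorem 2 from Theorem 1. In the Selberg trace formula [17] take the even function
$$
g(l)=t^{1/2}\,w(\pi\xi t/T)\,e(\xi t),\qquad t=2\cosh(l/2),
$$
and $h(k)=\int g(l)e^{ikl}dl$. On the support, for $l>0$, one has $t=e^{l/2}+O(1/T)$. The phase $2\pi\xi e^{l/2}-kl$ is stationary at $e^{l/2}=k/\pi\xi$. There its value is $-\theta(k)$ and its second derivative is $k/2$. Hence for $k\ge0$
$$
h(k)=\frac{2e^{i\pi/4}}{\sqrt\xi}\,w(k/T)\,e^{-i\theta(k)}+O\big(T^{-1}(1+k/T)^{-3}\big).
$$

The total variation of $d\mathcal N$ on $[0,k]$ is $O(1+k^2)$, so the error contributes $O(T)$. The elliptic and parabolic terms are trivially $O(T\ln T)$. The identity term is a multiple of $\int g'(l)\,dl/\sinh(l/2)$. This integral has no stationary point and is negligible. The same holds for the terms with $E_n\le1/4$. Therefore
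$$
D_T(\xi)=\frac{\sqrt\xi}2\,e^{-i\pi/4}\sum_P\frac{l_P^0}{\sqrt{t_P}}\,w\Big(\frac{\pi\xi t_P}T\Big)e(\xi t_P)+O(T\ln T).
$$

Partial summation gives (2). Conversely, suppose that $D_T(\xi)=o(T^{3/2})$ for all $w$. Approximating a sharp cut-off by smooth ones, and bounding the difference by the prime geodesic theorem, one gets $\beta_N(\xi)\to0$.

### 1.3 Arithmetic Groups

The second part of Theorem 1 is simple. An arithmetic group has a subgroup of finite index $d$ whose traces are integers of a totally real field $\mathbb F$, with all other conjugates in $[-2,2]$; see [18]. By the prime geodesic theorem for this subgroup, such traces carry at least a proportion $1/d+o(1)$ of the weight in $\beta_N$.

Put $K=10d$. By Minkowski's theorem there is an integer $\xi_0>0$ of $\mathbb F$ whose other conjugates are so small that, for all these traces, $\xi_0t$ lies within $1/(10K)$ of the rational integer $\operatorname{Tr}_{\mathbb F/\mathbb Q}(\xi_0t)$. The Fejér kernel of order $K$ is non-negative, and at such points it exceeds $K/2$. Averaging it over periodic orbits gives
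$$
1+2\sum_{n=1}^{K-1}|\beta_N(n\xi_0)|\ge5+o(1).
$$
So at least one of the $\beta_N(n\xi_0)$ does not tend to zero.

## 2 Distribution of Group Matrices

### 2.1 Three Inequalities

Let $\hat\mu$ be the Fourier transform of a finite positive measure $\mu$ on $\mathbb R^4$. Three standard facts will be used (see e.g. [19] for the first two).

**(A)** *Let $\mu$ be a probability measure. If $|\hat\mu(\zeta_i)|\ge\varepsilon$ for $i=1,\dots,n$ and $|\hat\mu(\zeta_i-\zeta_{i'})|\le\varepsilon^2/2$ for $i\ne i'$, then $n\le2/\varepsilon^2$.*

Indeed, the Cauchy inequality gives $n^2\varepsilon^2\le n+n^2\varepsilon^2/2$.

**(B)** *For a symmetric convex body $E$ with polar body $E^\circ$,*
$$
\frac1{|E|}\int_E|\hat\mu|^{2j}\asymp\mu^{\otimes2j}\{x_1+\dots+x_j-x_{j+1}-\dots-x_{2j}\in E^\circ\}.
$$
*Each side increases at most by a constant factor if its body is translated or dilated by a constant, or if $\mu$ is replaced by a smaller positive measure.*

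This is the majorant principle. It is proved by inserting a non-negative cut-off with non-negative Fourier transform.

**(C)** *Let $X,Y$ be independent random vectors with $|X_i|\le A_i$ and $|Y_i|\le B_i$, and let $X',Y'$ be independent copies. For any functions $a,b$ bounded by $1$,*
$$
|\langle a(X)b(Y)e(X\cdot Y)\rangle|^2\ll\prod_i(1+A_iB_i)\;\mathrm{Prob}\big(|X_i-X_i'|\le B_i^{-1}\ \forall i\big)\,\mathrm{Prob}\big(|Y_i-Y_i'|\le A_i^{-1}\ \forall i\big).
$$

This is the double large sieve of Bombieri and Iwaniec [20].

### 2.2 Boxes and Their Subdivision

A matrix of $G$ with non-zero lower left entry can be written as
$$
\begin{pmatrix}cx&cxz-1/c\\ c&cz\end{pmatrix}.
$$
In these coordinates the Haar measure is $|c|\,dc\,dx\,dz$. Let $\Omega_V$ be the box $0\le x<1$, $0\le z<1$, $V\le c<2V$.

Such boxes reproduce themselves exactly under subdivision. Let $q$ be a power of 2 and cut $[0,1)$ into intervals $I=[x_I,x_I+q^{-2})$. The part of $\Omega_V$ with $x\in I$ equals $g_I\Omega_W$, where
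$$
W=\frac Vq,\qquad g_I=\begin{pmatrix}1/q&qx_I\\0&q\end{pmatrix}.
$$

Let $\gamma$ be uniform in $\Gamma\cap\Omega_V$. Given that its coordinate $x$ lies in $I$, the matrix $\gamma'=g_I^{-1}\gamma$ is uniform in $g_I^{-1}\Gamma\cap\Omega_W$. Put
$$
\sigma(\zeta)=\langle e(\operatorname{tr}\zeta\gamma/V)\rangle,\qquad\sigma_I(\zeta)=\langle e(\operatorname{tr}\zeta\gamma'/W)\mid x\in I\rangle .
$$
If $\zeta_1,\zeta_2$ are the columns of $\zeta$, then
$$
\langle e(\operatorname{tr}\zeta\gamma/V)\mid x\in I\rangle=\sigma_I(L_I\zeta),\qquad L_I\zeta=(q^{-2}\zeta_1,\ \zeta_2+x_I\zeta_1). \tag{3}
$$
We write $|\zeta|=\max(|\zeta_1|,|\zeta_2|)$. The *height* $H(I)$ is the least norm of a matrix in $g_I^{-1}\Gamma$. It is bounded for compact surfaces.

**Lemma 1.** *There is $0<\delta<1$ such that the following holds when $W$ is large. Call $I$ good if $H(I)\le W^\delta$.*

*(i) Let $I$ be good and let $Q\subset[0,1)^2\times[1,2)$ be a product of intervals. The number of matrices in $g_I^{-1}\Gamma$ with $(x,z,c/W)\in Q$ is*
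$$
c_\Gamma W^2\Big(\int_Qy\,dx\,dz\,dy+O(W^{-\delta})\Big),\qquad c_\Gamma=1/\mathrm{vol}(G/\Gamma).
$$

*(ii) For $1\le H\le W^\delta$, the interval containing the coordinate $x$ of $\gamma$ has height larger than $H$ with probability $O(1/H)$.*

*(iii) If $I$ is good and $1\le|\zeta|\le W^{\delta/4}$, then $|\sigma_I(\zeta)|\ll|\zeta|^{-1/4}$.*

*Proof.* (i) This is the usual counting by mixing [21]. Write $g_I^{-1}\Gamma=b\Gamma$ with $\|b\|=H(I)$. Take a smooth bump $f\ge0$ of integral 1, supported within $\epsilon$ of the identity. Define on $G/\Gamma$ the function $f_b(u)=\sum_\gamma f(u\gamma b^{-1})$. Its Sobolev norms are bounded by a power of $\|b\|/\epsilon$. The decay of correlations [22] gives, for some $a,A>0$,
$$
\int_{G/\Gamma}f_1(u)f_b(gu)\,du=c_\Gamma+O\big(\|g\|^{-a}(\|b\|/\epsilon)^A\big).
$$
Integration over $g$ in a box counts the points of $b\Gamma$ in this box, smoothed by left and right shifts of size $\epsilon$. Such shifts change $x$, $z$ and $c/W$ by $O(\epsilon)$. So the error in (i) is $O(\epsilon+W^{-a}(\|b\|/\epsilon)^A)$. Choose $\epsilon=W^{-\delta}$ with $\delta$ small.

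(ii) Let $x\in I$, and let $u$ be lower triangular and close to the identity. The matrix
$$
\begin{pmatrix}q&0\\0&1/q\end{pmatrix}u\begin{pmatrix}1&-x\\0&1\end{pmatrix}
$$
differs from $g_I^{-1}$ by a bounded factor on the left. When $x\in[0,1)$ and $u$ are uniform, its image in $G/\Gamma$ has bounded density. The cosets with no representative of norm at most $H$ have measure $O(H^{-2})$. Hence a proportion $1-O(H^{-2})$ of the intervals have height at most $H$. Now count the points in these intervals, and in the whole box, by (i).

(iii) Up to a negligible error the phase is $y\,\omega(x,z)$, where $y=c/W$ and $\omega=(1,z)\,\zeta\,(x,1)^{\mathsf T}$. By (i) and partial summation in three variables, the average may be replaced by the integral with an error $O(|\zeta|^3W^{-\delta})=O(1/|\zeta|)$.

Outside a set of $x$ of measure $O(|\zeta|^{-1/4})$ one has $|x\zeta_1+\zeta_2|\ge|\zeta|^{3/4}$. For such $x$, outside a set of $z$ of measure $O(|\zeta|^{-1/4})$, one has $|\omega|\ge|\zeta|^{1/2}$. There the integral over $y$ is $O(|\zeta|^{-1/2})$. ∎

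### 2.3 From Boxes to Balls

A matrix of $G$ of large norm is, after rescaling, close to a matrix of rank one. Every $\Gamma$-orbit on the projective line is dense. By compactness, for large $V$ the shell $V<\|\gamma\|\le2V$ is therefore covered by a bounded number of sets
$$
\gamma_1\Omega_{V'}\gamma_2,\qquad V'\asymp V, \tag{4}
$$
with $\gamma_1,\gamma_2$ in a fixed finite subset of $\Gamma$.

Together with Lemma 1(i) this gives the known limit [23]
$$
N^{-2}\sum_{\gamma\in\Gamma}\delta_{\gamma/N}\to m . \tag{5}
$$
The measure $m$ is carried by the matrices $r\,\mathbf a\mathbf b^{\mathsf T}$, with unit vectors $\mathbf a,\mathbf b$, and is proportional to $r\,dr\,d\mathbf a\,d\mathbf b$. It is invariant under left and right multiplication by $G$.

## 3 Sums of Group Matrices

In this Section Theorem 3 is proved in three steps. First the large values of $S_V$ are counted in large regions of frequencies. This count is then converted into decay at small frequencies. The decay finally gives the count in the unit ball. The alternation between additive convolutions and the action of the group on frequencies is in the spirit of [12, 14].

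### The first step

**Lemma 2.** *Put $\eta=\delta/20$. There is $j$ with the following property. If a matrix $\rho$ has singular values $R,R'$ with $1/V\le R'\le R\le V$, then*
$$
\int_{\rho\mathcal B}|S_V|^{2j}+\int_{\mathcal B\rho}|S_V|^{2j}\ll\frac{RR'}{V^2}\,\Theta,\qquad\Theta=\frac1{RV}+\Big(\frac RV\Big)^{\eta/4}.
$$

*Proof.* We may assume that $V$ is large. The main task is to show that, for $0<\varepsilon\le1$, the set
$$
\Sigma=\{\zeta\in V\rho\mathcal B:\ |\sigma(\zeta)|\ge\varepsilon\}
$$
has measure
$$
|\Sigma|\ll\varepsilon^{-A}V^2RR'\,\Theta. \tag{6}
$$
Here and below $A$ denotes constants depending only on $\Gamma$. The idea is to follow the large values through successive subdivisions of the box, and to show that a fixed part of them stay large and separated.

Put $W_0=V$. Let $q_n$ be the power of 2 with $W_n^\eta\le q_n<2W_n^\eta$, and put
$$
W_{n+1}=W_n/q_n,\qquad D_n=W_n^\eta .
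$$
Stop at the first index $s$ for which
$$
W_s\le W_*=\max\big(\sqrt{V/R},\ C\varepsilon^{-3/\eta^2}\big),
$$
where $C$ is a large constant. Let $I_n$ be the interval of length $(W_n/V)^2$ which contains the coordinate $x$ of the random matrix $\gamma$. By (3), for each $\zeta$ the sequence $M_n(\zeta)=\sigma_{I_n}(L_{I_n}\zeta)$ is a martingale bounded by 1, with $M_0=\sigma$.

Choose a maximal $D_0$-separated set $Z_0\subset\Sigma$. The random set $Z_{n+1}$ is obtained from $Z_n$ by removing every $\zeta$ for which one of the following happens:

1. the interval $I_n$ is not good;
2. $|M_{n+1}(\zeta)|<\varepsilon/2$;
3. $|L_{I_{n+1}}(\zeta-\zeta')|<D_{n+1}$ for some other $\zeta'\in Z_n$.

Then $Z_n$ is determined by $I_n$, the set $L_{I_n}Z_n$ is $D_n$-separated, and $|M_n|\ge\varepsilon/2$ on $Z_n$. Fix $\zeta\in Z_0$ and consider the three events.

By Lemma 1(ii), the first has probability $O(W_n^{-\delta})$ at stage $n$.

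For the second, stop the martingale when its modulus first drops below $\varepsilon/2$. Since $|M_0(\zeta)|\ge\varepsilon$, with probability at least $\varepsilon/2$ this never happens.

For the third, fix a good $I_n$ with $\zeta\in Z_n$. One has $L_{I_{n+1}}=L_JL_{I_n}$, where $J$ is the interval of length $q_n^{-2}$ which gives the position of $I_{n+1}$ inside $I_n$. Let $\lambda=L_{I_n}(\zeta-\zeta')$. Since $|\lambda|\le2q_n^2|L_J\lambda|$, only points $\zeta'$ with $|\lambda|\le8W_n^{3\eta}$ can cause a removal. The mutual distances of their images lie between $W_n^\eta$ and $W_n^{\delta/4}$. By Lemma 1(iii) and (A), there are $O(\varepsilon^{-2})$ of them.

For each of them $|\lambda|\ge D_n$. The inequality $|\lambda_2+x_J\lambda_1|<D_{n+1}$ then confines $x_J$ to an interval of length $4D_{n+1}/D_n\le4W_n^{-\eta^2}$. By Lemma 1(i), the third event therefore has probability $O(\varepsilon^{-2}W_n^{-\eta^2})$.

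The $W_n$ decrease at least geometrically. So the first and third events, over all $n<s$, have total probability $O(\varepsilon^{-2}W_*^{-\eta^2})$. This is at most $\varepsilon/4$ when $C$ is large. Hence
$$
\langle|Z_s|\rangle\ge\varepsilon|Z_0|/4 .
$$

On the other hand, the first column of a point of $L_{I_s}Z_s$ has length at most $RW_s^2/V\ll\varepsilon^{-A}$. Its second column lies in an ellipse with semi-axes $2VR$ and $2VR'$. These points are $D_s$-separated, and $D_s\gg(V/R)^{\eta/4}$. Therefore
$$
|Z_0|\ll\varepsilon^{-A}\,VR'\,(1+VR/D_s)\ll\varepsilon^{-A}V^2RR'\,\Theta .
$$

The balls of radius $D_0$ around $Z_0$ cover $\Sigma$. By Lemma 1(iii) and (A), each of them contains at most $2/\varepsilon^2$ points of $\Sigma$ which are $C\varepsilon^{-8}$-separated. So each ball meets $\Sigma$ in a set of measure $O(\varepsilon^{-34})$, and (6) follows.

Take $2j>A$, integrate (6) over $\varepsilon$, and put $\zeta=V\psi$. This gives the required bound on $\rho\mathcal B$ for the average over $\Gamma\cap\Omega_V$. By (4) and (B) it holds for a shell as well.

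The ball $B_V$ is a union of shells of radii $V/2^n$, with weights $O(4^{-n})$. For such a shell the singular values of $\rho$ can be brought into the admissible range by factors at most $2^n$. By (B), the bound for the shell exceeds the required one by a factor $2^{O(n)}$, with an exponent independent of $j$. For large $j$, Minkowski's inequality gives a convergent series.

Finally, the adjugate $\psi\mapsto\bar\psi$ maps $\mathcal B\rho$ onto $\bar\rho\mathcal B$. It preserves $S_V$, because $\operatorname{tr}\psi\gamma=\operatorname{tr}\bar\psi\gamma^{-1}$ and $B_V=B_V^{-1}$. This gives the bound on $\mathcal B\rho$. ∎

### The second step

Let $u,v$ be independent and uniform in $B_U$, and put $\mathcal S_U(\psi)=\langle e(\operatorname{tr}\psi uv)\rangle$. We claim that, for some $\kappa>0$,
$$
|\mathcal S_U(\psi)|\ll\Big(\|\psi\|+\frac1{U^2\|\psi\|}\Big)^\kappa . \tag{7}
$$

It is enough to consider $U^{-2}\le\|\psi\|\le1$. Two applications of Hölder's inequality give
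$$
|\mathcal S_U(\psi)|^{j^2}\le|\langle a(X)b(Y)e(\operatorname{tr}\psi XY)\rangle| .
$$
Here $|a|,|b|\le1$, and $X,Y$ are independent sums of $j$ uniform elements of $B_U$.

Let $\rho$ be the matrix $U\psi$, with its smaller singular value raised to $1/U$ if necessary. Denote its singular values by $R\ge R'$. Apply (C) in the singular bases of $\psi$. The square of the right side is
$$
\ll(RR'U^2)^2\;\mathrm{Prob}\big(\|\rho(X-X')\|\ll1\big)\;\mathrm{Prob}\big(\|(Y-Y')\rho\|\ll1\big).
$$
The bodies $\rho\mathcal B$ and $\mathcal B\rho$ have volume $\asymp(RR')^2$. By (B) and Lemma 2, each probability is $\ll\Theta/(RR'U^2)$. Thus $|\mathcal S_U(\psi)|^{j^2}\ll\Theta$. Since $R=U\|\psi\|$, this proves (7).

### The third step

Consider a ball of radius $c\,\varepsilon^{2/\kappa}$, with $c$ small. By (7) and (A), the part of it where $|\mathcal S_U|\ge\varepsilon$ is covered by $2/\varepsilon^2$ balls of radius $O(\varepsilon^{-2/\kappa}U^{-2})$. Inside $\mathcal B$ this level set therefore has measure $O(\varepsilon^{-A}U^{-8})$. After increasing $j$,
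$$
\int_{\mathcal B}|\mathcal S_U|^{2j}\ll U^{-8}. \tag{8}
$$

Now subdivide $\Omega_N$ with $q\asymp W\asymp\sqrt N$. For $H=1,2,4,\dots$ up to $W^\delta$, let $\Gamma_H$ be the set of $\gamma\in\Gamma\cap\Omega_N$ whose interval has height in $(H/2,H]$. Put
$$
f_H(\psi)=N^{-2}\sum_{\gamma\in\Gamma_H}e(\operatorname{tr}\psi\gamma).
$$
By Lemma 1(ii), $|f_H|\ll1/H$.

For $\gamma\in\Gamma_H$ choose $b\in g_I^{-1}\Gamma$ with $\|b\|\le H$. Then $\gamma=(g_Ib)(b^{-1}\gamma')$ is a product of two elements of $B_U$, with $U\asymp H\sqrt N$. So the measure which defines $f_H$ is at most $O(H^4)$ times the distribution of $uv$. From (B) and (8), $\int_{\mathcal B}|f_H|^{2j}\ll H^{8j}N^{-4}$. Hence for $j'\ge6j$
$$
\int_{\mathcal B}|f_H|^{2j'}\ll H^{10j-2j'}N^{-4}\le H^{-j'/3}N^{-4}.
$$

These bounds can be added over $H$ by Minkowski's inequality. The remaining matrices contribute $O(N^{-\delta/2})$ to the normalized sum at every $\psi$, which is acceptable when $j'\ge4/\delta$. This proves the moment bound for the box. It passes to shells by (4) and (B), and to $B_N$ by Minkowski's inequality. The second form of Theorem 3 is (B). ∎

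## 4 A Second Absolute Value

Let $|\cdot|_*$ be any absolute value on the abstract field $\mathbb C$, archimedean or not. Let $\|\cdot\|_*$ be the largest absolute value of the entries of a matrix or a vector. For a hyperbolic $g\in\Gamma$ with eigenvalues $\lambda^{\pm1}$ put
$$
\chi(g)=\big|\ln|\lambda|\big|,\qquad\chi_*(g)=\big|\ln|\lambda|_*\big| .
$$

We use Takeuchi's criterion [18] in the following form. The group $\Gamma$ is arithmetic if its traces are integers of a number field, and if every embedding of this field which moves some $(\operatorname{tr}\gamma)^2$ sends the traces to a bounded set.

The archimedean part of the next lemma is a case of length spectrum rigidity (cf. [24]). A direct proof is short.

**Lemma 3.** *If $\Gamma$ is not arithmetic, there are an absolute value $|\cdot|_*$ and hyperbolic elements $g,h\in\Gamma$ such that*
$$
\chi_*(g)/\chi(g)>\chi_*(h)/\chi(h). \tag{9}
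$$

*Proof.* Suppose, on the contrary, that for every absolute value $\chi_*=c\,\chi$ with a constant $c$.

The field generated by the traces is finitely generated. If some trace is not an algebraic integer, this field has a discrete non-archimedean absolute value which exceeds 1 at that trace. Extend it to $\mathbb C$. The element in question is hyperbolic, since elliptic and parabolic traces are algebraic integers. So $c>0$. But $\chi_*(\gamma)=\max(0,\ln|\operatorname{tr}\gamma|_*)$ takes values in a discrete subgroup of $\mathbb R$. Then so do all lengths, which contradicts the prime geodesic theorem. Thus the traces are integers of a number field.

Take an embedding of this field, extend it to an automorphism $\phi$ of $\mathbb C$, and put $|x|_*=|\phi(x)|$. If $c=0$, all transformed traces lie in $[-2,2]$. It remains to show that $c>0$ forces $\phi$ to fix every squared trace.

Diagonalize a hyperbolic $g$, with $|\lambda|>1$. Choose $h\in\Gamma$ whose four entries in this basis are non-zero, and let $\alpha,\alpha'$ be its diagonal entries. Then $\operatorname{tr}g^nh=\alpha\lambda^n+\alpha'\lambda^{-n}$. For large $n$ this gives a convergent expansion
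$$
\chi(g^nh)=n\chi(g)+\sum_{k\ge0}c_k\lambda^{-2nk},\qquad c_1=\frac{\alpha\alpha'-1}{\alpha^2}\ne0 .
$$
In the same way, with $\mu=\phi(\lambda)^{\pm1}$ and $|\mu|>1$,
$$
\chi_*(g^nh)=n\chi_*(g)+\operatorname{Re}\sum_{k\ge0}c_k^*\mu^{-2nk}.
$$
The two expansions are proportional, so the exponential $\lambda^{-2n}$ occurs in the second. That is, $\lambda^2=\mu^{2k}$ for some $k\ge1$. The numbers $\lambda$ and $\mu$ have the same positive logarithmic Weil height, so $k=1$. Hence $\phi$ fixes $(\operatorname{tr}g)^2$.

For an arbitrary $\gamma\in\Gamma$ choose a hyperbolic $g$ such that $g^n\gamma$ is hyperbolic for all large $n$. The sequence $(\operatorname{tr}g^n\gamma)^2$ obeys the linear recurrence with characteristic roots $1,\lambda^2,\lambda^{-2}$, whose coefficients are fixed by $\phi$. Running it back to $n=0$ shows that $\phi$ fixes $(\operatorname{tr}\gamma)^2$. By Takeuchi's criterion $\Gamma$ is arithmetic. ∎

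Fix $g,h$ as in (9). They have no common eigenvector. Otherwise, by discreteness, they would have a common power, and the ratios in (9) would be equal. For a large integer $L$ define
$$
a_n=g^{k(n)}h^n,\qquad k(n)=\Big\lfloor(3L-n)\frac{\chi(h)}{\chi(g)}\Big\rfloor,\qquad L\le n<2L .
$$
These matrices have almost the same ordinary size. With $M=e^{3L\chi(h)}$, as $L\to\infty$,
$$
\|a_n\|\asymp M,\qquad a_n/\|a_n\|=\pm\,\mathbf e\mathbf f^{\mathsf T}+o(1). \tag{10}
$$
Here $\mathbf e,\mathbf f$ are fixed unit vectors, and $\mathbf e$ is the expanding eigenvector of $g$. In the second absolute value, by contrast, their sizes are widely spread.

**Lemma 4.** *Fix $\Delta>0$. For a non-zero matrix $Y$ and an interval $J$ of length $\Delta$, the proportion of $n$ with $\ln\|a_nY\|_*\in J$ tends to zero as $L\to\infty$, uniformly in $Y$ and $J$.*

*Proof.* It is enough to treat a non-zero column $y$. Let $\ell$ be the left eigenvector of $g$ whose eigenvalue is the larger one for $|\cdot|_*$. For $i\ne0$ the linear forms $\ell$ and $\ell h^i$ are independent. Hence for every integer $Q$ there is $c_Q>0$, independent of $y$, such that
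$$
|\ell h^ny|_*\ge c_Q\|h^ny\|_*
$$
for all but at most one of any $Q$ consecutive values of $n$.

Expand $y$ in the eigenvectors of $h$. For the values of $n$ which satisfy the last inequality,
$$
\ln\|a_ny\|_*=k(n)\chi_*(g)+\max\big(c_++n\chi_*(h),\ c_--n\chi_*(h)\big)+O_Q(1),
$$
where $c_\pm\ge-\infty$ depend on $y$. Up to $O_Q(1)$ this is one of two linear functions of $n$. Their slopes are $\pm\chi_*(h)-\chi(h)\chi_*(g)/\chi(g)$, and both are negative by (9). So at most $L/Q+O_{Q,\Delta}(1)$ values of $n$ give a point of $J$. As $Q$ is arbitrary, the lemma follows. ∎

## 5 Non-arithmetic Groups

From now on $\Gamma$ is not arithmetic. In Sect. 5.1 the first part of Theorem 1 is reduced to a statement about matrices. In Sect. 5.2 it is shown that one non-zero amplitude would force many large values of $S_N$. In Sect. 5.3 their number is found to contradict Theorem 3.

### 5.1 From Orbits to Matrices

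It suffices to prove that, for every continuous function $f$ of compact support on the space of matrices,
$$
N^{-2}\sum_{\gamma\in\Gamma}f(\gamma/N)\,e(\xi\operatorname{tr}\gamma)\to0 \tag{11}
$$
uniformly on compact subsets of $\xi\ne0$.

Indeed, let $0\le\Psi\le1$ be continuous with compact support on $\Gamma\backslash G$. It is the sum of the translates of a compactly supported function $\Psi_0$ on the unit tangent bundle of the hyperbolic plane. The integral $\oint_P\Psi$ over the primitive orbit equals the sum, over the matrices $\gamma$ in the class $P$, of the integrals of $\Psi_0$ along their oriented axes.

Each such integral is a continuous, compactly supported function of the projector onto the expanding eigenvector of $\gamma$. For $\|\gamma\|\ll N\asymp\operatorname{tr}\gamma$ this projector is $\gamma/\operatorname{tr}\gamma+O(N^{-2})$. So (11) gives
$$
\sum_Pw(t_P/N)\,e(\xi t_P)\oint_P\Psi=o(N^2)
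$$
for every continuous $w$ with compact support in $(0,\infty)$.

For a compact surface take $\Psi=1$. In general, periodic orbits are equidistributed [25]: $N^{-2}\sum_{t_P\le N}\oint_P\Psi$ tends to the mean value of $\Psi$. This mean value can be chosen arbitrarily close to 1. By the prime geodesic theorem we may then replace $\oint_P\Psi$ by $l_P^0$, and $w$ by a sharp cut-off.

### 5.2 Propagation of a Peak

Suppose that (11) fails. Then there are sequences $N\to\infty$ and $\xi=\xi_N$, with $|\xi|\asymp1$, along which
$$
N^{-2}\sum_\gamma e(\xi\operatorname{tr}\gamma)\,\delta_{\gamma/N}
$$
converges to a non-zero measure. All limits in $N$ are now taken along this sequence. By (5) the limit has a bounded density with respect to $m$. This density is invariant under conjugation by $\Gamma$.

The matrices of rank one with a given non-zero trace form the quotient of $G$ by the diagonal subgroup. The group $\Gamma$ acts ergodically on this quotient, because the geodesic flow is ergodic. Hence the density is a function $F(\operatorname{tr}x)$ of the trace alone. Multiplying $N$ by a constant, we may assume that $F$ does not vanish almost everywhere on $(-1,1)$.

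Put $\xi'=\xi+\tau/N$ with a fixed real $\tau$. Let $\bar m$ be the restriction of $m$ to $\mathcal B$, normalized to mass 1. The left invariance and homogeneity of $m$ give, for fixed $u\in\Gamma$ and $U>0$,
$$
S_{N/U}(\xi'u)\to\Phi(u/U),\qquad\Phi(y)=\int F(\operatorname{tr}yx)\,e(\tau\operatorname{tr}yx)\,d\bar m(x).
$$

The function $\Phi$ depends only on the singular values of $y$. It is continuous for $y\neq0$, as one sees by integrating first over the radial variable. For singular values $(1,0)$, the variable $\operatorname{tr}yx$ has a positive density on $(-1,1)$. So $\tau$ can be chosen in such a way that $\Phi\ne0$ there.

Consequently there are $0<\varepsilon<1/2$ and a number $\omega$ of modulus 1 such that
$$
\lim_N\operatorname{Re}\,\omega S_{N/U}(\xi'u)\ge\varepsilon\qquad\text{if } U\ge1/\varepsilon\ \text{ and }\ U\le\|u\|\le(1+\varepsilon)U. \tag{12}
$$
It is important that (12) holds for *every* $u\in\Gamma$ in this shell, and not only for typical ones.

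### 5.3 Counting Coincidences

We choose in turn a large integer $K$, then $L$, then $U$, and finally let $N\to\infty$. No constant below depends on $L$, $U$ or $N$. Let $j$ be the integer of Theorem 3.

For $1\le i\le K$ put $V_i=C_1U/(|h^i\mathbf e|M)$. By (10) there are constants $C_1,C_2$, depending only on $g$ and $h$, such that for large $L$
$$
2U\le\|h^ia_n\|\,V_i\le C_2U. \tag{13}
$$

Let $\vartheta(u)$ be the indicator of the shell in (12). For large $U$, a proportion at least $c\,\varepsilon$ of the elements $v\in B_{V_i}$ have $\vartheta(h^ia_nv)=1$, where $c>0$ depends only on $C_2$. Indeed, by (5) the matrix $v/V_i$ is distributed in the limit as $r\,\mathbf a\mathbf b^{\mathsf T}$. For a fixed proportion of the directions $\mathbf a$, the number $s=|h^ia_n\mathbf a|V_i/U$ lies in $[3/2,C_2]$. The condition is then $1\le rs\le1+\varepsilon$.

**The lower bound.** For $\gamma\in B_{N/U}$ define
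$$
G_i(\gamma)=\Big\langle\,\Big|\big\langle\vartheta(h^ia_nv)\,e(\xi'\operatorname{tr}h^ia_nv\gamma)\big\rangle_{v\in B_{V_i}}\Big|^{2j}\Big\rangle_{L\le n<2L}.
$$
Then $0\le G_i\le1$. By (12) and Hölder's inequality, $\langle G_i\rangle_\gamma\ge\varepsilon_1$, where $\varepsilon_1>0$ does not depend on $K$.

Fix $K\ge6\varepsilon_1^{-3}$. The mean cube of $K^{-1}\sum_iG_i$ is at least $\varepsilon_1^3$, and triples with a repeated index contribute at most $3/K$ to it. Hence there are distinct $i_1,i_2,i_3$ with
$$
\langle G_{i_1}G_{i_2}G_{i_3}\rangle_\gamma\ge\varepsilon_1^3/2. \tag{14}
$$

Introduce the random matrix
$$
Z=X_1+X_2+X_3,\qquad X_r=h^{i_r}a_{n_r}Y_r .
$$
Here $n_r$ is uniform in $[L,2L)$, and $Y_r=v_1+\dots+v_j-v_{j+1}-\dots-v_{2j}$ with summands uniform in $B_{V_{i_r}}$. All choices are independent. Expand (14), average over $\gamma$, and bound $\vartheta$ by 1. This gives
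$$
\big\langle|S_{N/U}(\xi'Z)|\big\rangle\ge\varepsilon_1^3/2 .
$$
So with probability at least $\varepsilon_1^3/4$ the matrix $Z$ takes a value $z$ with $|S_{N/U}(\xi'z)|\ge\varepsilon_1^3/4$.

There are only $O(U^4)$ such values. To see this, note that $Z$ takes values in a finite set which does not depend on $N$. For large $N$ the points $\xi'z$ are therefore more than $U/N$ apart. The function $S_{N/U}$ has Lipschitz constant $O(N/U)$, so each such value contributes $\gg(N/U)^{-4}$ to $\int|S_{N/U}|^{2j}$. By (13) all these points lie in a ball of radius $O(U)$. By Theorem 3 and (B), the integral over this ball is $\ll U^4(N/U)^{-4}$.

Let $Z'$ be an independent copy of $Z$. The Cauchy inequality now gives a bound for *exact* coincidences:
$$
\mathrm{Prob}(Z=Z')\gg U^{-4}. \tag{15}
$$

**The upper bound.** Since $K$ is fixed, all $V_i\asymp V=U/M$. We first show that, for $r\ne r'$ and any matrix $z$,
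$$
\mathrm{Prob}(X_r+X_{r'}=z)\ll U^{-4}. \tag{16}
$$

Fix $n_r,n_{r'}$ and put $b=(h^{i_r}a_{n_r})^{-1}h^{i_{r'}}a_{n_{r'}}$. The vectors $h^{i_r}\mathbf e$ and $h^{i_{r'}}\mathbf e$ are not parallel. The inverse of a matrix of $G$ is its adjugate, so (10) gives $\|b\|\asymp M^2$.

The equation in (16) has the form $Y_r+bY_{r'}=z'$. It confines $bY_{r'}$ to a ball of radius $O(V)$. Hence, in a singular basis of $b$, one row of $Y_{r'}$ lies in a given disc of radius $O(V/M^2)$. The other row has length $O(V)$. For $V\ge M^2$ this region is covered by $O(V^4/M^4)$ unit balls, so by Theorem 3 it has probability $O(M^{-4})$. Once $Y_{r'}$ is known, $Y_r$ has to take one prescribed value, which has probability $O(V^{-4})$. This proves (16).

The equation $Z=Z'$ is a relation between six independent terms. All six vanish with probability $O(V^{-24})$, which is $o(U^{-4})$ as $U\to\infty$ with $L$ fixed. Otherwise, by the triangle inequality, two of them are non-zero and their norms $\|\cdot\|_*$ differ at most by a factor 5.

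Consider a given pair of terms. The factors $h^i$ with $i\le K$ change $\ln\|\cdot\|_*$ by $O(1)$. By Lemma 4, the pair is non-zero with comparable norms with probability at most $\epsilon(L)$, where $\epsilon(L)\to0$ independently of $U$. Whatever the pair is, one of the sums $Z,Z'$ contains two terms outside it. Given the other four terms, the equation then holds with probability $O(U^{-4})$, by (16). Summation over the fifteen pairs gives
$$
\limsup_{U\to\infty}U^4\,\mathrm{Prob}(Z=Z')\ll\epsilon(L),
$$
uniformly in $i_1,i_2,i_3$.

For large $L$ this contradicts (15). Hence (11) holds, and the proofs of Theorems 1 and 2 are complete. ∎

## 6 Summary

The amplitudes in the form factor (1) make sense for any hyperbolic surface of finite area. They are the mean values of $e(\xi t_P)$ over periodic orbits. They vanish at all non-zero frequencies if and only if the surface is not arithmetic. In terms of the spectrum, arithmetic surfaces are the only ones for which
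$$
\int w(k/T)\exp\Big(-2ik\ln\frac k{\pi\xi}+2ik\Big)\,d\mathcal N(k)
$$
can be of the order $T^{3/2}$.

In particular, the orientation-preserving Hecke groups with $n=5,8,10,12$ have no such peaks, in spite of the large multiplicities reported for them in [1, 8]. The same is true of every surface with a transcendental trace, however close it is to an arithmetic one.

The proof has two parts. For every group, the large values of $S_N$ have bounded density in the space of frequencies (Theorem 3). For a non-arithmetic group, a single peak would generate large values of unbounded density, because a second absolute value prevents sums of group matrices from coinciding.

The argument gives no rate of decay in Theorem 1. It concerns peaks whose phase stays coherent over a range of momenta comparable with $T$, as the peaks in (1) do. It does not determine the remaining part of the form factor, and it does not prove the Poisson or random matrix conjectures at the scale of the mean level spacing.
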